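\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}
\numberwithin{equation}{section}
\def\ve{\varepsilon}
\def\p{\partial}
\def\cn{\operatorname{cn}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}

\title{Arnold diffusion to infinity in explicit networks of Duffing oscillators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that two Duffing oscillators joined by a strong, periodically modulated linear spring have solutions whose amplitude tends to infinity like $\log t$, whatever trigonometric polynomials are taken as external forces. No genericity assumption is made. Thus Lagrangian stability fails for explicit polynomial networks of any number $m\ge2$ of oscillators. The main step is a lower bound, valid at every large energy, for an exponentially small splitting of invariant manifolds.
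\end{abstract}

\section{Introduction}

A linear spring driven at its own frequency gains energy without bound. A hardening spring need not, because its frequency rises with the amplitude and moves out of resonance. Littlewood and Moser asked whether this effect keeps every solution bounded for all time, a property called Lagrangian stability. Morris \cite{Mo} proved it for $\ddot x+2x^3=f(t)$ with periodic $f$. Dieckerhoff and Zehnder \cite{DZ} proved it for
\begin{equation}\label{one}
\ddot x+x^{2n+1}+\sum_{j=0}^{2n}p_j(t)x^j=0
\end{equation}
with smooth periodic coefficients, by enclosing every orbit of the period map in an invariant curve.

Yuan, Chen and Li \cite{YCL} took up the problem for the networks
\begin{equation}\label{net}
\ddot x_i+x_i^{2n+1}+\frac{\p F}{\p x_i}(x,t)=0,\qquad i=1,\dots,m,
\end{equation}
where $F$ is a polynomial in $x$ of degree at most $2n+1$ with analytic periodic coefficients. They showed that quasi-periodic solutions fill a set whose relative measure tends to one at large amplitude; see \cite{Ch} for finitely smooth coefficients. For $m\ge2$ these tori do not separate the phase space, so the question whether \emph{all} solutions are bounded remains.

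This is a question about Arnold diffusion \cite{Ar} in an analytic, a priori stable system. Any drift is exponentially slow (compare \cite{GZ,Bo}), and a given polynomial potential leaves no room for further perturbation. Most results on analytic diffusion use a specially built perturbation \cite{Ar,Zh} or a generic one \cite{GT,CL,DZh}. The energy growth in Mather's problem \cite{BT,DLS0} needs a chaotic leading part, whereas the leading part of \eqref{net} is integrable. The closest result for a concrete system is that of Guardia, Paradela and Seara \cite{GPS}. They overcome an exponentially small splitting in the restricted three-body problem, along a cylinder filled with periodic orbits, and obtain a drift over a finite range which grows as the eccentricity tends to zero. We know of no earlier explicit system \eqref{net} with analytic coefficients and an unbounded solution.

In this paper we couple two cubic equations of the form \eqref{one}, each of them Lagrange stable:
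\begin{equation}\label{main}
\ddot x_j+x_j^3+b_j(t)x_j^2+a_j(t)x_j+p(t)x_{3-j}=f_j(t),\qquad j=1,2 .
\end{equation}
All coefficients are $2\pi$-periodic entire functions, real on the real axis; trigonometric polynomials are the main example. The amplitude of the $j$-th oscillator is $r_j=(x_j^4+2\dot x_j^2)^{1/4}$.

Let us describe the method. Where $r_1\approx r_2\approx\omega\gg1$, the phase difference of the oscillators obeys a modulated pendulum equation with a transverse homoclinic orbit. One turn of this pendulum changes $\omega$ by an exponentially small amount, and we must show that this amount is not identically zero at \emph{any} large $\omega$. Following Lazutkin's approach to separatrix splitting (see \cite{Ge,BM}), we continue the invariant manifolds to a complex singularity, where a pole of $x_1$ meets a pole of $x_2$. There the dynamics converges to the recurrence
\begin{equation}\label{inner}
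X_{k+1}-2X_k+X_{k-1}=X_k^{-2},
\end{equation}
which does not depend on the coefficients. At this point one would normally have to show that a Stokes constant is nonzero. We avoid this. A cubic symmetry of \eqref{inner} and an argument of Ushiki's type \cite{Us} show that its stable and unstable curves differ. Counting zeros then turns this qualitative fact into a lower bound $e^{-C\omega}$ on the real domain.

By $C,c$ we denote positive constants, independent of $\omega$, whose values may change. A quantity is called \emph{negligible} if it is $O(e^{-M\omega})$ for every $M$ as $\omega\to\infty$.

\begin{thm}\label{T1}
Let $a_j,b_j,f_j$ be arbitrary, and let the coupling be of one of the following kinds:
\begin{enumerate}
\item $p=\mu P$, where $P$ is nonconstant and has no real zero, and $|\mu|\ge\mu_0(P)$;
\item $p=\mu+\mu'\cos t$, where $\mu>0$ lies outside a discrete subset of $(0,\infty)$, and $0<|\mu'|\le\mu_0'(\mu)$.
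\end{enumerate}
Then there is $C_0\ge1$ with the following property. For every Lipschitz function $A:[0,\infty)\to[C_0,\infty)$ with $|\dot A|\le e^{-C_0A}$, equation \eqref{main} has a solution such that
\[
|r_j(t)-A(t)|\le C_0\qquad\text{for all } t\ge0,\ j=1,2 .
\]
In particular, there are solutions with $r_j(t)=C_0^{-1}\log t+O(1)$ as $t\to\infty$, and solutions with $\liminf r_j<\limsup r_j=\infty$.
\end{thm}

For example, the system
\[
\ddot x_1+x_1^3+\mu(2+\cos t)x_2=k\sin t,\qquad \ddot x_2+x_2^3+\mu(2+\cos t)x_1=0
\]
has unbounded solutions for every large $\mu$ and every $k\in\mathbb R$. For larger networks we obtain the following.

\begin{thm}\label{T2}
The following networks have solutions whose largest amplitude is $c\log t+O(1)$, and so are not Lagrange stable:
\begin{enumerate}
\item \eqref{net} with $n=1$ and $F=\mu(2+\cos t)x_1x_2+x_1(x_3^2+\dots+x_m^2)$, for every $m\ge2$ and every large $\mu$;
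\item $\ddot x_i+x_i^3+b(t)x_i^2+a(t)x_i+P(t)\sum_{j\ne i}x_j=f(t)$, for every nonconstant $P$ without real zeros, every even $m\ge m_0(P)$ and all $a,b,f$.
\end{enumerate}
\end{thm}

\begin{rmk}
The logarithmic rate is optimal among solutions with $r_1-r_2$ bounded. In that region there is only one fast angle, and by Neishtadt's averaging theorem \cite{Ne} the passage from amplitude $\omega$ to $\omega+1$ takes time at least $e^{c\omega}$.
\end{rmk}

\begin{rmk}
In contrast with Arnold's example, the perturbation need not vanish on the invariant cylinder, and the dynamics on the cylinder need not be integrable.
\end{rmk}

\begin{rmk}
The proof does not cover constant coupling or $n\ge2$, and we do not compute $\mu_0$. It says nothing about the measure of the set of unbounded solutions.
\end{rmk}

\section{Normal Form}

Replacing $x_j$ by $x_j-b_j(t)/3$ removes the quadratic terms. This alters only $a_j$ and $f_j$, and changes $r_j$ by $O(1)$. Replacing $x_2$ by $-x_2$ if necessary, we assume $p>0$.

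The substitution $x(t)=\kappa\tilde x(\kappa(t-t_0))$ replaces $p$ by $\kappa^{-2}p(t_0+t/\kappa)$ and the period by $T=2\pi\kappa$. In case 1, let $t_0\le0$ be a minimum point of $p$, of even order $k$, and put $\kappa^2=p(t_0)$, $\beta=\kappa^{-k}$. In case 2, put $t_0=0$, $\kappa^2=\mu$, $\beta=\mu'/\mu$. It suffices to prove Theorem \ref{T1} for
\begin{equation}\label{sys}
\ddot x_j+x_j^3+\p_jF=0,\qquad F=px_1x_2+\sum_j\big(\tfrac12a_jx_j^2-f_jx_j\big),\qquad p=1+\beta\hat p_\beta,
\end{equation}
with $\beta\ne0$ small. As $\beta\to0$, $\hat p_\beta$ converges locally uniformly in $\mathbb C$ to $\hat p(t)=ct^k$ or $\hat p(t)=\cos(t/\kappa)$, respectively. On each horizontal strip we have, uniformly for small $\beta$,
\begin{equation}\label{p}
\Re p\ge\tfrac12,\qquad |p|\le C,\qquad |\hat p_\beta'(t)|\le C(1+|t|)^C .
\end{equation}

Let $\cn$ be the Jacobi function of modulus $1/\sqrt2$ and $4K$ its period. It satisfies $\cn''=-\cn^3$, $2(\cn')^2+\cn^4=1$ and $\cn(\theta+2K)=-\cn\theta$. Its poles are simple and lie at $iK+2K\mathbb Z+2iK\mathbb Z$. Put $x_j=r_j\cn\theta_j$ and $\dot x_j=r_j^2\cn'\theta_j$. Then $(\theta_j,I_j=r_j^3/3)$ are canonical variables, the Hamiltonian is $H=\frac14(r_1^4+r_2^4)+F$, and
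\begin{equation}\label{aa}
\dot\theta_j=r_j+r_j^{-2}\cn\theta_j\,\p_jF,\qquad \dot r_j=-r_j^{-1}\cn'\theta_j\,\p_jF .
\end{equation}
For a large number $\omega$ we set $\ve=1/\omega$ and
\[
\phi=\tfrac12(\theta_1+\theta_2),\quad q=\theta_1-\theta_2,\quad r=\tfrac12(r_1+r_2)=\omega+y,\quad v=r_1-r_2 .
\]
Here $\phi$ is taken modulo $4K$. The map $\iota:(\phi,q)\mapsto(\phi+2K,q+4K)$ does not change the physical state. Now \eqref{aa} reads
\[
\tfrac{d}{dt}(\phi,y,q,v)=(\omega,0,0,0)+X(\phi,y,q,v,t,\ve),
\]
where $X$ is holomorphic for $|\Im\phi|+\frac12|\Im q|<K$ and small $\ve$. At $\ve=0$ the mean of $X$ over $\phi$ is $(y,0,v,2pW'(q))$. Here $W=V(0)-V$ and, by the Fourier series of $\cn$,
\begin{equation}\label{V}
V(q)=\frac1{4K}\int_0^{4K}\cn(\phi+\tfrac q2)\cn(\phi-\tfrac q2)\,d\phi
=\frac{\pi^2}{K^2}\sum_{j=1,3,5,\dots}\frac{\cos(j\pi q/2K)}{\cosh^2(j\pi/2)} .
\end{equation}
Thus $W>0$ on $(0,4K)$ and $W''(0)>0$. The averaged system contains the pendulum
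\begin{equation}\label{pend}
\dot q=v,\quad \dot v=2p(t)W'(q),\qquad\text{with energy}\quad G=\tfrac14v^2-pW,\quad \dot G=-\dot pW .
\end{equation}
Introduce
\[
q_*=2K+2iK,\qquad \xi=i(q-q_*),\qquad \tau(q)=\int_{2K}^q\frac{dq}{2\sqrt{W}} .
\]
The inverse function $q_0=\tau^{-1}$ is the separatrix of \eqref{pend} for $p=1$.

\begin{lem}\label{LW}
$W$ is meromorphic for $|\Im q|<4K$, with simple poles at $\pm2iK+2K\mathbb Z$ and no others. The function $\tau$ maps the rectangle $0<\Re q<4K$, $|\Im q|<2K$ conformally onto a domain $|\Im t|<\varphi(|\Re t|)$, where $\varphi$ is nondecreasing and $\varphi(s)=\rho+s+o(s)$ as $s\to0$, with $\rho>0$. Near $q_*$,
\begin{equation}\label{u}
W=\frac{2\pi}{K\xi}+O(1),\qquad u:=\tau(q)-i\rho=-ic\,\xi^{3/2}(1+O(\xi)).
\end{equation}
\end{lem}

\begin{proof}
In \eqref{V} write $\cosh^{-2}(j\pi/2)=4e^{-j\pi}+O(e^{-2j\pi})$ and sum the geometric series. This gives the poles and the expansion of $W$. For $0<\alpha<\pi$, Abel summation gives
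\[
\Im W\Big(\frac{2K\alpha}{\pi}+2iK\Big)=\frac{2\pi^2}{K^2}\Big(\frac1{2\sin\alpha}-\sum_{j=1,3,\dots}\big(1-\tanh\tfrac{j\pi}2\big)\sin j\alpha\Big)>0,
\]
because the sum has modulus less than $1/10$. On the other three sides of the square $0<\Re q,\Im q<2K$, $W$ is real. Its polar parts at the two upper corners have positive imaginary part in the square. By the minimum principle, $\Im W>0$ in the square.

Also $W>0$ on $\Re q=2K$, and $W(4K-q)=W(q)$. Hence $W$ omits $(-\infty,0]$ on the rectangle. So $\Re\tau'>0$ there, and $\tau$ is univalent since the rectangle is convex.

On the left side of the square $W<0$, so this side is mapped to a horizontal half-line coming from $-\infty$. On the top side $\Re\tau'>0>\Im\tau'$, and its image ends at the point $i\rho=\tau(q_*)$ of the positive imaginary axis. Integration gives the expansion of $u$, and with it the slope of $\varphi$ at $0$. The rest of the boundary is obtained by symmetry.
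\end{proof}

We use $u$ as a coordinate in place of $q$, and define:
\begin{itemize}
\item $S^-=\{u\ne0:-\frac{9\pi}8\le\arg u\le-\frac\pi4\}$ and $S^+=\{u\ne0:-\frac{3\pi}4\le\arg u\le\frac\pi8\}$, convex cones with $\pm1\in\operatorname{int}S^\pm$;
\item $\mathcal D^\pm=\{u\in S^\pm:|\Re u|\le\ell_0,\ \Im u\ge-\frac32\rho\}$, with $\ell_0$ small and fixed;
\item $\mathbb D_j=\{t\in\mathbb C:|t|\le\rho+j\}$;
\item $U=v/(2\sqrt W)$, so that $U^2=p+G/W$, and $\dot u=U$ along \eqref{pend}.
\end{itemize}

\begin{lem}\label{LP}
For small $\beta\ne0$, the unstable manifold of $(q,v)=(0,0)$ and the stable manifold of $(4K,0)$ for \eqref{pend} contain holomorphic graphs $G=G^-(u,t)$ and $G=G^+(u,t)$, respectively, over neighbourhoods of $\mathcal D^\mp\times\mathbb D_3$, with the following properties.
\begin{enumerate}
\item On these graphs $|p-1|,|U-1|\le10^{-3}$. At $\xi=0$ the functions $G^\pm$ are holomorphic in $(\sqrt\xi,t)$.
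\item A solution starting on the graph of $G^\pm$ tends to the corresponding equilibrium along the half-line $t\pm\mathbb R_+$, and stays in $|\Im q|<2K$.
\item $G^--G^+$ has a simple zero $t=t^0(u)\in\mathbb D_1$, continuous on the closure of $\mathcal D^-\cap\mathcal D^+$ and real for real $q$. In particular \eqref{pend} has a transverse homoclinic orbit, $q$ being taken modulo $4K$.
\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{p} there are $b$ and $\theta<1$ with $|b^2-2W''(0)p|\le\theta b^2$ on a given strip. On a horizontal half-line write the equation as
\[
-\ddot q+b^2q=(b^2-2W''(0)p)q+O(q^3),
\]
and prescribe a small value of $q$ at the endpoint. Inverting the left side gives a contraction in a sup norm with a small exponential weight. So the local manifolds have size and decay rate uniform in $\beta$, and they converge locally uniformly to $G=0$ as $\beta\to0$.

Continue them with $q$ as independent variable:
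\begin{equation}\label{qode}
\frac{dt}{dq}=\frac1{2\sqrt{G+pW}},\qquad \frac{dG}{dq}=\frac{-\dot pW}{2\sqrt{G+pW}} .
\end{equation}
By \eqref{u}, this system is regular at $q_*$ in the variable $\sqrt\xi$. Since $p\to1$ on compact sets, continuous dependence gives the graphs, over any fixed $t$-disc, and assertion 1.

For $p=1$, assertion 2 follows from Lemma \ref{LW}. It persists on the compact part $|u|\ge\ell_0/2$. A solution starting closer to $u=0$ reaches that part inside $S^\pm$, because $|\dot u-1|\le10^{-3}$.

Integrating $\dot G=-\dot pW$ along the two half-lines and using \eqref{p}, we get at $q=2K$, for complex $t$ near $0$,
\[
\beta^{-1}(G^+-G^-)\longrightarrow\mathcal M(t)=\int_{\mathbb R}\hat p'(t+s)\,W(q_0(s))\,ds\qquad(\beta\to0).
\]
The function $W(q_0(s))$ is positive, even and exponentially decaying, so $\mathcal M(0)=0$. In case 1, $\mathcal M'(0)>0$. In case 2, $\mathcal M'(0)=-\kappa^{-2}\int\cos(s/\kappa)W(q_0(s))\,ds$. This is analytic in $\kappa>0$ and negative for large $\kappa$, so it vanishes only for a discrete set of $\mu=\kappa^2$, which we exclude. Hurwitz's theorem now gives a simple real zero at $q=2K$. The flow of \eqref{qode} carries this transverse intersection to all $u$, including $u=0$, with $t^0(u)$ close to $u+i\rho$.
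\end{proof}

From now on $\beta$ is fixed; its choice did not involve $a_j,f_j$. Constants may depend on all coefficients. Since $p>0$, the linearization of \eqref{pend} at the origin is hyperbolic with positive multipliers. An entire periodic Floquet matrix $Q(t)$ reduces it to $\operatorname{diag}(\lambda_1,-\lambda_1)$.

\begin{lem}\label{LT}
For all large $\omega$ there is a real analytic function $Z=(\vartheta,y,q,v)(\psi,t;\omega)$, of periods $4K$ in $\psi$ and $T$ in $t$ and of class $C^1$ in $\omega$, with the following property. For each $\sigma$, on $|\Im\psi|\le K/2$, $|\Im t|\le\sigma$, we have $Z,\p_\omega Z=O(\ve)$ as $\omega\to\infty$, and the defect
\[
e=(\omega\p_\psi+\p_t)Z-X(\psi+\vartheta,y,q,v,t,\ve)
\]
is negligible.
\end{lem}

\begin{proof}
Use the Banach algebra norm $\|Z\|_\sigma=\sum|Z_{kl}|e^{K|k|/2+\sigma|l|}$, with frequencies $k\in\frac\pi{2K}\mathbb Z$ and $l\in\frac{2\pi}T\mathbb Z$. The substitution $Z\mapsto X(Z)$ is holomorphic and bounded on a small ball. A bar denotes the mean over $\psi$, and a tilde the remainder.

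Let $\Pi$ be the multiplier $\chi(\ve l)$, where $\chi$ is smooth, even, equal to $1$ near $0$ and supported in $[-\frac\pi{4K},\frac\pi{4K}]$. Let $BZ=(y,0,v,2pW''(0)q)$. We solve
\[
\tilde Z=(\omega\p_\psi+\p_t)^{-1}\Pi\,\widetilde{X(Z)},\qquad
(\p_t-B)\bar Z=\overline{X(Z)}-B\bar Z-(0,\mathsf c,0,0),
\]
where $\mathsf c$ is the mean over $(\psi,t)$ of the $y$-component of $X(Z)$.

The operator in the first equation has norm $O(\ve)$, since $|\omega k+l|\ge\pi\omega/4K$ on the modes involved. In the second, $\p_t-B$ has a bounded inverse on right sides whose $y$-component has mean zero. Indeed, we use $Q$ for $(q,v)$, choose the mean of $y$ so that the equation for $\vartheta$ is solvable, and let $\vartheta$ have mean zero. The right side of the second equation is $O(\ve)$ at $Z=0$. Its derivative is $O(1)$ in $\tilde Z$ and $O(\ve+\|Z\|_\sigma)$ in $\bar Z$.

Hence we have a contraction of a small ball in the norm $\|\bar Z\|_\sigma+C\|\tilde Z\|_\sigma$, with $C$ large. The fixed point and its $\omega$-derivative are $O(\ve)$. By uniqueness it does not depend on $\sigma$.

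The defect is $-(1-\Pi)\widetilde{X(Z)}-(0,\mathsf c,0,0)$. The first term has norm $O(e^{-c(\sigma'-\sigma)\omega})$ for every $\sigma'$, with $c$ independent of $\sigma'$, so it is negligible. Let $\mathcal A(t)=\oint\sum I_j\,d\theta_j$ be the action of the loop parametrized by $\psi$ at real time $t$. A Hamiltonian flow preserves actions, so only the defect contributes to $\dot{\mathcal A}$:
\[
\dot{\mathcal A}=-\mathsf c\oint\sum r_j^2\,d\theta_j+\text{negligible}.
\]
The integral is $8K\omega^2(1+o(1))$ and $\mathcal A$ is periodic. Therefore $\mathsf c$ is negligible.
\end{proof}

Let $\Phi$ and $\Psi$ be the time-$T$ maps of \eqref{sys} and \eqref{pend}, and put $w=(q,v)$. One step of averaging in a complex neighbourhood and Cauchy's estimate give, for bounded $v$,
\[
\Phi=\Phi_0+O(1/r)\ \text{ in } C^3,\qquad \Phi_0(\phi,r,w)=(\phi+Tr,r,\Psi(w)).
\]
We cut off $\Phi-\Phi_0$ so that it vanishes for $r\le r_0$ and is unchanged for $r\ge r_0+1$. The resulting map is defined for all $r\in\mathbb R$ and is uniformly close to $\Phi_0$.

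Fix $\lambda>0$ small compared with $\lambda_1T$, and then $r_0$ large. Normally hyperbolic manifolds persist together with their stable and unstable fibrations \cite{Fe,HPS,El}. With Lemma \ref{LP}, this gives an invariant cylinder $\Lambda$ near $w=0$ and a homoclinic cylinder $\Gamma$, both graphs over $(\phi,r)$, and diffeomorphisms $\Omega^\pm:\Gamma\to\Lambda$ such that
\begin{equation}\label{wave}
\operatorname{dist}(\Phi^{\pm n}z,\Phi^{\pm n}\Omega^\pm z)\le Ce^{-\lambda n},\qquad z\in\Gamma,\ n\ge0 .
\end{equation}
These objects are uniformly $C^1$-close to those of $\Phi_0$. Vectors tangent to $\Lambda$ or $\Gamma$ grow at most like $Ce^{\lambda|n|/2}$ under $\Phi^n$.

The circle given by $Z(\cdot,0;\omega)$ lies near $\Lambda$ and is invariant up to a negligible error. Its distance from $\Lambda$ is therefore negligible: apply the normal contraction of $\Phi$ and of $\Phi^{-1}$ to the maxima of its stable and unstable coordinates. For large $r$ we take $(\psi,\omega)$ as coordinates on $\Lambda$, through $(\phi,r)=(\psi+\vartheta(\psi,0;\omega),\omega+y(\psi,0;\omega))$. Then
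\begin{equation}\label{in}
\Phi|_\Lambda(\psi,\omega)=(\psi+T\omega,\omega)+\text{negligible}.
\end{equation}
The scattering map \cite{DLS} $\mathcal S=\Omega^+\circ(\Omega^-)^{-1}$ has the form
\begin{equation}\label{sc}
\mathcal S(\psi,\omega)=\big(\psi-2K+\Delta_1(\psi,\omega),\ \omega+\Delta(\psi,\omega)\big),\qquad \|\Delta_1\|_{C^1},\|\Delta\|_{C^1}\le\tfrac1{10}.
\end{equation}

\section{Splitting Theorem}

\begin{thm}\label{TS}
There is $C_1$ such that, for every large $\omega$,
\[
\max_\psi\Delta(\psi,\omega)\ge e^{-C_1\omega},\qquad \min_\psi\Delta(\psi,\omega)\le-e^{-C_1\omega}.
\]
\end{thm}

We prepare the proof by three lemmas on the complex dynamics. In this section points related by $\iota$ are not identified.

The torus of Lemma \ref{LT} and its image under $\iota$ are graphs over $(\phi,t)$. Let $q^0,q^1$ be their $q$-components and $e^0,e^1$ their defects, all as functions of $(\phi,t)$. Add to $X$ the negligible term
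\[
\frac{q^1-q}{q^1-q^0}\,e^0+\frac{q-q^0}{q^1-q^0}\,e^1 .
\]
For this modified system both tori are invariant and carry the flow $\dot\psi=\omega$. It need not be Hamiltonian. Let $\mathcal P$ be its return map from $\phi=0$ to $\phi=4K$, defined by integration along real $\phi$, with $t$ as a dependent variable. Put
\[
h=4K\ve,\qquad E=\ve^2\big(H-\tfrac12\omega^4\big)-\big(p+\tfrac12a_1+\tfrac12a_2\big)V(0).
\]
The prefix $\delta$ denotes the increment under $\mathcal P$.

\begin{lem}\label{LR}
Let $d=2K-|\Im q|>0$ and $\eta=\ve d^{-3/2}$. Suppose that $|\Im t|$, $|q|$, $|E|$ and $d^{1/2}|v|$ are bounded by a given constant, and that $\eta$ is small enough. Then $(t,q,v,E)$ are coordinates on the section, $\mathcal P$ is holomorphic, and
\begin{equation}\label{ret}
\begin{aligned}
\delta t&=h(1+O(\eta d)),&\qquad \delta q&=hv+O(\eta^2d),\\
\delta v&=2hpW'(q)+O(\eta^2d^{-1/2}),&\delta E&=-h\dot pW(q)+O(\ve\eta d^{-1}).
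\end{aligned}
\end{equation}
\end{lem}

\begin{proof}
For $|y|,|v|\le Cd^{-1/2}$ we have $E=2\omega y+O(d^{-2})$. By Rouch\'e's theorem, $E$ determines $y=O(\eta d^{-1/2})$.

Let $\varrho(\phi)\ge d/2$ be the distance from the points $\phi\pm q/2$, with the initial $q$, to the poles of $\cn$. Then $\int_0^{4K}\varrho^{-k}d\phi\le Cd^{1-k}$ for $k\ge2$. Suppose that $q$ has moved by less than $d/10$, $t$ by less than $1$, and $y,v$ by less than $d^{-1/2}$. Then $\cn^{(k)}\theta_j=O(\varrho^{-k-1})$ and $r_j=\omega(1+O(\eta d))$. So \eqref{aa} gives
\begin{align*}
dt/d\phi&=\ve(1+O(\eta d)),\qquad \dot q=v+O(\ve\varrho^{-2}),\\
\dot r_j&=-\cn'\theta_j\,(p\cn\theta_{3-j}+a_j\cn\theta_j)+O(\eta d\varrho^{-3}),\\
\ve^2\dot H&=\dot p\cn\theta_1\cn\theta_2+\tfrac12\textstyle\sum\dot a_j\cn^2\theta_j+O(\eta d\varrho^{-2}).
\end{align*}
Hence $r_j$ moves by $O(\ve d^{-2})=O(\eta d^{-1/2})$, $q$ by $O(\eta d)$ and $t$ by $O(\ve)$. The supposition therefore holds on all of $[0,4K]$.

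Freezing $(q,t)$ changes the main terms in the last two lines by $O(\eta d\varrho^{-4})$ and $O(\eta d\varrho^{-3})$. With $q$ frozen, the means of $\cn'\theta_1\cn\theta_2$, $\cn\theta_1\cn'\theta_2$, $\cn'\theta_j\cn\theta_j$ and $\cn^2\theta_j$ are $V'(q)$, $-V'(q)$, $0$ and $V(0)$. Integration gives \eqref{ret}.
\end{proof}

Each of the two tori meets the section in an invariant curve. Since $t-\ve\psi$ is constant along the flow on the torus, this curve has a parametrization $\gamma(s)$ with $s=t+O(\ve^2)$ and $\mathcal P\gamma(s)=\gamma(s+h)$.

On it $y=O(\ve)$, so $E$ is holomorphic and bounded on each strip. By \eqref{ret}, $\delta E=O(h^2)$ there, and Cauchy's estimate gives $dE/ds=O(h)$. Up to $\iota$, the two curves differ by half a turn of $\phi$, which changes $E$ by $O(h)$. After subtracting a bounded real constant from $E$, we thus have $E=O(h)$ on both curves.

\begin{lem}\label{LG}
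There is $R$ such that, for large $\omega$, the map $\mathcal P$ has invariant holomorphic graphs
\[
(U,E)=(U^\pm,E^\pm)(u,t),\qquad u\in\mathcal D^\pm,\quad |u|\ge Rh,\quad t\in\mathbb D_2,
\]
real for real $(q,t)$. They continue the unstable manifold of the curve near $q=0$ (sign $-$) and the stable manifold of the curve near $q=4K$ (sign $+$). On the whole domain,
\begin{equation}\label{gr}
|U^\pm-1|\le\tfrac1{50},\qquad |U^\pm-\sqrt{p(t)}|\le C\big(|u|^{2/3}+h/|u|\big),
\end{equation}
and $\sup|E^\pm-G^\pm|\to0$ as $\omega\to\infty$.
\end{lem}

\begin{proof}
We treat the sign $-$. For the other sign, reverse the order of the indices.

\emph{Away from the singularity.} Where $d\ge c$, \eqref{ret} says that $\mathcal P=\mathrm{id}+hY+O(h^2)$ with $Y=(1,v,2pW',-\dot pW)$. This is the pendulum with an extra variable $E$, and $E-G$ is a first integral of $Y$.

Write a backward orbit as $\gamma(s+kh)+Q(s+kh)\zeta_k$, where $Q$ acts on the components $(q,v)$. Then
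\[
\zeta_{k+1}=\zeta_k+h\operatorname{diag}(0,\lambda_1,-\lambda_1,0)\zeta_k+h\mathcal N_k(\zeta_k),\qquad \mathcal N_k(0)=0,\quad D\mathcal N_k=O(h+|\zeta_k|).
\]
Prescribe the expanding component at $k=0$ and sum the others from $-\infty$. These Lyapunov--Perron equations form a contraction in the norm $\sup_{k\le0}e^{\lambda_1|k|h/2}|\zeta_k|$, uniformly in $h$. They give a holomorphic local unstable manifold of fixed size. It converges to that of $Y$, on which $E=G$.

Fix any $\ell'>0$. By Lemma \ref{LP}, the compact part $|u|\ge\ell'$, $t\in\mathbb D_3$ of the limit graph is the image of a piece of the local manifold under the flow of $Y$ for a fixed real time $s'$. The maps $\mathcal P^{[s'/h]}$ converge to this flow. So for large $\omega$ we get an invariant graph over that part, converging to $G=E=G^-$. We call it the outer graph.

\emph{Near the singularity.} On $\mathcal D^\pm$ we have $d\asymp|u|^{2/3}$, $|W|\asymp|u|^{-2/3}$ and $\eta\asymp h/|u|$. For $U$ near $1$, Taylor's formula and \eqref{ret} give
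\begin{equation}\label{sing}
\delta u=h\big(U+O(h/|u|)\big),\qquad \delta E=O(h|u|^{-2/3}),\qquad \delta G=O(h|u|^{-2/3}+h^2|u|^{-8/3}).
\end{equation}
In $\delta G$ the two terms $\pm hvpW'$ cancel.

Let $\ell$ be small, $u_0\in S^-$, $Rh\le|u_0|\le\ell$ and $t_0\in\mathbb D_2$. Put $N=\lceil4\ell/h\rceil$ and $\ell^{(k)}=|u_0|+|k|h$. We seek an orbit $(u_k,t_k,G_k,E_k)$, $-N\le k\le0$, which starts on the outer graph and ends over $(u_0,t_0)$. The unknowns range over the polydisc
\[
|u_k-u_0-kh|<\tfrac1{10}|k|h,\quad |t_k-t_0|<\tfrac12,\quad |G_k|<c_0(\ell^{(k)})^{-2/3},\quad |E_k|<1+\sup|G^-| .
\]
There $u_k\in S^-$ and $\frac14\ell^{(k)}\le|u_k|\le2\ell^{(k)}$. For small $c_0$ we also have $|U_k-1|\le1/50$. The required orbits are the fixed points of
\begin{align*}
(u_k,t_k)&\mapsto(u_0,t_0)-\sum_{k\le j<0}(\delta u_j,\delta t_j),\\
(G_k,E_k)&\mapsto(\text{outer graph at }(u_{-N},t_{-N}))+\sum_{-N\le j<k}(\delta G_j,\delta E_j).
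\end{align*}
By \eqref{sing}, the new values satisfy
\begin{gather*}
|u_k-u_0-kh|\le(\tfrac1{50}+C/R)|k|h,\qquad |t_k-t_0|\le C\ell,\qquad |E_k|\le\sup|G^-|+C\ell^{1/3}+o(1),\\
|G_k|\le C+Ch(\ell^{(k)})^{-5/3}\le C(\ell^{2/3}+1/R)(\ell^{(k)})^{-2/3}.
\end{gather*}
For small $\ell$ and large $R$, this holomorphic map sends the polydisc into a compact subset of itself. By the Earle--Hamilton theorem \cite{EH} it has a unique fixed point, which is attracting and hence holomorphic in $(u_0,t_0)$. Its values at $k=0$ define the graph.

For each fixed $\ell'>0$, invariance shows that the points with $\ell^{(k)}\ge4\ell'$ lie on the outer graph. So the new graph continues the outer one, and it is invariant by analytic continuation. The bound on $G_0$ gives \eqref{gr}.

Finally, let $|u_0|\le\ell'\le\ell$ and $k=-\lceil4\ell'/h\rceil$. Then $|E_0-E_k|\le C\ell'^{1/3}$, $|t_0-t_k|\le C\ell'$ and $E_k-G^-(u_k,t_k)\to0$. Since $G^-$ is uniformly continuous and $\ell'$ is arbitrary, $E^--G^-\to0$ uniformly.
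\end{proof}

We now magnify the singularity. Put
\[
t_*=t^0(0),\quad p_*=p(t_*),\qquad \hat\xi=\ve^{-2/3}\xi,\quad \hat v=\ve^{1/3}v,\quad z=u/h .
\]
Return to the equations in the proof of Lemma \ref{LR}, with $t=t_*$, with $\hat\xi,\hat v$ bounded and with $\Re\hat\xi$ large. They give $d\hat\xi/d\phi=i\hat v$, up to a term whose integral is $o(1)$. The poles come close only at $\phi=K$ and $\phi=3K$.

Outside the windows of radius $\ve^{1/3}$ about these two points, $\hat v$ changes by $o(1)$. Inside a window $\hat\xi$ changes by $o(1)$, so it may be frozen. The frozen integrand has period $2K$. Hence, up to $o(\ve^{-1/3})$, each window contributes to $v$ one half of $2hp_*W'$. By \eqref{u}, $i\hat v$ then jumps by $8\pi p_*\hat\xi^{-2}+o(1)$.

It follows that, in the linear coordinates
\[
(X_0,X_1)=(16\pi Kp_*)^{-1/3}\,(\hat\xi-iK\hat v,\ \hat\xi+iK\hat v),
\]
the map $\mathcal P$ converges to $\mathcal L^2$, where $\mathcal L(X_0,X_1)=(X_1,2X_1-X_0+X_1^{-2})$ is the birational map of \eqref{inner}.

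By Montel's theorem, every sequence $\omega\to\infty$ has a subsequence along which $U^\pm(hz,t)$ converges locally uniformly for $z\in\operatorname{int}S^\pm$, $|z|>R$. Let $U^\pm_\infty(z)$ be the limits at $t=t_*$. They define curves $\mathcal C^\pm$ invariant under $\mathcal L^2$. By \eqref{u}, \eqref{gr} and \eqref{sing}, on these curves
\begin{equation}\label{lim}
\mathcal L^2:\ z\mapsto g_\pm(z)=z+\sqrt{p_*}+O(1/z),\qquad X_0,X_1=c\,(iz/\sqrt{p_*})^{2/3}(1+O(1/z)).
\end{equation}

\begin{lem}\label{LI}
$U_\infty^--U_\infty^+$ is not identically zero on the common sector.
\end{lem}

\begin{proof}
By \eqref{lim}, forward orbits far out on $\mathcal C^+$ escape with $\arg X_k\to\pi/3$, and backward orbits on $\mathcal C^-$ escape with $\arg X_k\to-\pi/3$. The map
\[
\Sigma(X_0,X_1)=e^{2\pi i/3}(X_1,X_0)
\]
conjugates $\mathcal L$ to $\mathcal L^{-1}$.

We claim that $\Sigma\mathcal C^-$ and $\mathcal C^+$ share an open piece. Take any large $X_0$ in a thin sector about the direction $\pi/3$. By \eqref{lim} and Rouch\'e's theorem, each of the two curves carries a forward orbit starting with this $X_0$. Call them $X_k$ and $\tilde X_k$. They stay in $|\arg X-\pi/3|<\pi/6$ and grow like $k^{2/3}$. Their difference $d_k$ satisfies
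\[
d_{k+1}+d_{k-1}=(2+\alpha_k)d_k,\qquad \alpha_k=-X_k^{-1}\tilde X_k^{-2}-X_k^{-2}\tilde X_k^{-1},\qquad \Re\alpha_k>0 .
\]
So $|d_k|$ is convex, is $o(k)$ and vanishes at $k=0$. Hence $d_k\equiv0$, which proves the claim.

Next we parametrize $\mathcal C^+$. On a thin convex sector far out in the direction $\sqrt{p_*}$, with vertex $z_0$, we have $g_+'=1+O(z^{-2})$. Thus $(g_+^n(z)-g_+^n(z_0))/\sqrt{p_*}$ converges to a function with derivative $p_*^{-1/2}(1+O(1/z))$, which conjugates $g_+$ to translation by $1$. This function is univalent, and its image contains a sector about a real half-line. We get a parametrization $\mathbf X(\zeta)$, injective on that sector, with
\[
\mathbf X(\zeta+1)=\mathcal L^2\mathbf X(\zeta).
\]
Since $\mathcal L^{-1}$ is rational, $\mathbf X$ extends meromorphically to $\mathbb C$. Call $\zeta$ regular if the forward $\mathcal L$-orbit of $\mathbf X(\zeta)$ is defined and finite. Only countably many $\zeta$ are not regular.

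Let $\mathcal R$ be the connected Riemann surface of all irreducible germs of curves in $\mathbb P^1\times\mathbb P^1$ obtained by analytic continuation of $\mathcal C^+$. Then $\mathbf X$ lifts to a holomorphic map $\mathbb C\to\mathcal R$. The lift is injective. Otherwise, since it is open, two distinct regular points would have the same image, and iterating into the sector would contradict injectivity there.

Lift once more, to the universal cover of $\mathcal R$, which is a subset of $\mathbb P^1$. An injective holomorphic map $\mathbb C\to\mathbb P^1$ omits just one point. So the image of $\mathbb C$ omits at most one point of $\mathcal R$.

Suppose now that $U_\infty^-\equiv U_\infty^+$. Then $\mathcal C^-$ belongs to $\mathcal R$, and the claim gives $\Sigma\mathcal R=\mathcal R$. So $\mathcal R$ is invariant under $\Sigma^2$, which is multiplication by $e^{4\pi i/3}$ and commutes with $\mathcal L$. Hence there are regular $\zeta,\zeta'$ with
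\[
\mathbf X(\zeta'+n)=e^{4\pi i/3}\,\mathbf X(\zeta+n)\qquad\text{for all } n\ge0 .
\]
This is impossible, since the components of both $\mathbf X(\zeta+n)$ and $\mathbf X(\zeta'+n)$ have arguments tending to $\pi/3$.
\end{proof}

\section{Proof of the Splitting Theorem}

A nonzero periodic holomorphic function cannot decay faster than exponentially in the imaginary direction. We need a version of this fact for functions which are only roughly periodic. Let $\mathcal Q_y=\{\zeta:|\Re\zeta|\le2,\ |\Im\zeta-y|\le1\}$.

\begin{lem}\label{LZ}
Let $L_\nu\to\infty$. Let $D_\nu,g_\nu,\mathfrak m_\nu$ be holomorphic on $\{|\Re\zeta|<10,\ |\Im\zeta|<L_\nu\}$ and real on the real axis. Assume that $D_\nu\circ g_\nu=\mathfrak m_\nu D_\nu$ wherever both sides are defined, and that
\[
|g_\nu(\zeta)-\zeta-1|\le\frac1{10},\qquad |g_\nu'-1|+|\mathfrak m_\nu-1|\le\min\Big\{\frac1{10},\frac C{L_\nu-|\Im\zeta|}\Big\}.
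\]
Assume also that $D_\nu(\zeta+iL_\nu)$ converges, locally uniformly for $|\Re\zeta|<10$, $\Im\zeta<0$, to a function which is not identically zero. Then $\max_{\mathcal Q_0}|D_\nu|\ge e^{-C'L_\nu}$ along a subsequence, for some $C'$.
\end{lem}

\begin{proof}
We drop $\nu$ and pass to subsequences freely. In particular we assume that $g(\zeta+iL)-iL$ converges. Put $\Theta=D'/D$ and $J(\zeta)=\int_{[\zeta,g(\zeta)]}\Theta$. Then
\begin{equation}\label{Th}
(\Theta\circ g)\,g'=\Theta+\mathfrak m'/\mathfrak m .
\end{equation}

Take $|x|\le5$ such that no $D_\nu$ vanishes on $\Re\zeta=x$. Consider the quadrilateral bounded by $[x+iy_1,x+iy_2]$, its image under $g$, and the two segments joining corresponding endpoints. By \eqref{Th} and the argument principle,
\begin{equation}\label{count}
2\pi i\,\#\{\text{zeros of $D$ inside}\}=J(x+iy_1)-J(x+iy_2)+O(1),
\end{equation}
where $O(1)$ is the increment of $\log\mathfrak m$.

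Choose $y_2=-y_1=L-c_1$, with $c_1\in(1,2)$ such that the limit function has no zero on the limit of the top side. By convergence and reality, the right side of \eqref{count} is bounded. Finitely many such quadrilaterals cover $\{|\Re\zeta|\le4,\ |\Im\zeta|\le L-3\}$. So the number of zeros in this set is bounded independently of $\nu$. Using \eqref{count} again, for a fixed $x$ near $0$, we see that $J(x+iy)$ is uniformly bounded for $|y|\le L-3$, wherever it is defined.

We claim that $\mathcal F=\max_{|y|\le L-5}\iint_{\mathcal Q_y}|\Theta|$ is bounded. Suppose that $\mathcal F\to\infty$, and let the maximum be attained at $y_\nu$. Near the two ends $\Theta$ converges in $L^1_{\rm loc}$, so $L-|y_\nu|\to\infty$.

The functions $\Theta(\zeta+iy_\nu)/\mathcal F$ eventually have $L^1$ norm at most $1$ on each $\mathcal Q_y$. By \eqref{Th}, they are also bounded in $L^1$ on the wider boxes with $|\Re\zeta|\le5/2$. Their polar parts tend to zero in $L^1_{\rm loc}$, since the number of zeros is bounded. So they converge on $|\Re\zeta|<5/2$, in $L^1_{\rm loc}$ and locally uniformly off a finite set, to a holomorphic function $\Theta_\infty$. It satisfies $\iint_{\mathcal Q_y}|\Theta_\infty|\le1$ for all $y$, with equality at $y=0$.

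The maps $g(\zeta+iy_\nu)-iy_\nu$ converge to a translation by some $\mathsf e$ with $|\mathsf e-1|\le1/10$. By \eqref{Th}, $\Theta_\infty$ has period $\mathsf e$. It therefore extends to a bounded entire function, and is constant. Since $J/\mathcal F\to0$, its integral over a period is zero. Thus $\Theta_\infty=0$, a contradiction.

Since $|\nabla\log|D||=|\Theta|$, the function $y\mapsto\iint_{\mathcal Q_y}\log|D|$ has Lipschitz constant $\mathcal F$. It is bounded below at $y=L-5$. Hence it is at least $-CL$ at $y=0$.
\end{proof}

We now show that
\begin{equation}\label{abs}
\max_\psi|\Delta(\psi,\omega)|\ge e^{-C\omega}\qquad\text{for some $C$ and all large }\omega .
\end{equation}
If not, this maximum is negligible along a sequence $\omega_\nu\to\infty$. We work along this sequence and assume that the limits $U_\infty^\pm$ exist.

\medskip
\emph{Step 1: the splitting function.} Let $u\in\mathcal D^-\cap\mathcal D^+$, $|u|\ge Rh$. By Lemmas \ref{LP} and \ref{LG} and Hurwitz's theorem, $E^--E^+$ has a unique zero $t_\omega(u)$ in a disc of fixed radius about $t^0(u)$. This zero is holomorphic in $u$, and $t_\omega-t^0\to0$ uniformly. On that disc,
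\begin{equation}\label{simple}
|(E^--E^+)(u,t)|\ge c\,|t-t_\omega(u)|.
\end{equation}
Put $\zeta=\tau(q)/h=(u+i\rho)/h$ and
\[
D(\zeta)=(U^--U^+)(u,t_\omega(u)).
\]
Then $D(z+i\rho/h)\to U^-_\infty(z)-U^+_\infty(z)$, which is not identically zero by Lemma \ref{LI}. Let $g(\zeta)$ be the $\zeta$-coordinate of the image under $\mathcal P$ of the point of the unstable graph over $(u,t_\omega(u))$.

Let $|\Re\zeta|<10$ and $-1\le\Im\zeta<L:=\rho/h-R'$, with $R'$ large. By \eqref{gr} and \eqref{sing}, $|g(\zeta)-\zeta-1|\le1/10$. The same bound holds on a $u$-disc of radius $c|u|$, so $g'=1+O(h/|u|)$.

Rescale the coordinate $u$ on this disc by the factor $1/|u|$, and keep $(t,U,E)$. In these coordinates $\mathcal P=\mathrm{id}+O(h/|u|)$ on a polydisc of fixed size, by Lemma \ref{LR}. By Cauchy's estimate, $D\mathcal P=I+O(h/|u|)$, and both graphs are uniformly Lipschitz.

The points of the two graphs over $(u,t_\omega(u))$ differ by $(0,0,D,0)$. So their images differ by $(0,0,D,0)+O(h|D|/|u|)$. Hence, at the base point $(u',t')$ of the first image,
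\[
E^--E^+=O(h|D|/|u|),\qquad U^--U^+=D+O(h|D|/|u|).
\]
By \eqref{simple}, $t'-t_\omega(u')=O(h|D|/|u|)$. Therefore
\[
|D\circ g-D|\le C\,\frac h{|u|}\,|D| .
\]
Thus $\mathfrak m=(D\circ g)/D$ has only removable singularities, and $\mathfrak m=1+O(h/|u|)$.

The functions $D,g,\mathfrak m$ are real for real $\zeta$. We extend them by reflection to $|\Im\zeta|<L$. Lemma \ref{LZ} applies and gives $\max_{\mathcal Q_0}|D|\ge e^{-C\omega}$ along a subsequence.

\medskip
\emph{Step 2: comparison with real homoclinic orbits.} Consider the solution of \eqref{sys} which passes through $(\Omega^-)^{-1}(\psi,\omega)$ at $t=0$. As $\omega\to\infty$, its $w$-component converges on bounded time intervals to the homoclinic orbit of Lemma \ref{LP}, because that orbit is locally unique.

Fix $M$ and let $n=[M\omega]$. By \eqref{wave} and \eqref{in}, at time $-nT$ the solution is within $Ce^{-\lambda M\omega}$ of the torus of Lemma \ref{LT}. Since $\Delta$ is negligible, at time $nT$ it is equally close to the image of the \emph{same} torus under $\iota$. Its crossings of the section form a pseudo-orbit of $\mathcal P$ with negligible errors.

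For $-nT\le t\le-t_1$, with $t_1$ large and fixed, $w$ is small. In the local coordinates of the proof of Lemma \ref{LG}, the linear part does not expand the directions transverse to the unstable manifold. So one step multiplies the distance to the local unstable manifold by at most $1+\lambda h/3T$, and adds a negligible error. (Inductively, this also keeps $E$ small.) At time $-t_1$ the distance is therefore $O(\omega e^{-\lambda M\omega/2})$, and over a further bounded time it grows by a bounded factor.

The same argument applies backwards in time to the stable manifold. Since $M$ is arbitrary, every crossing with $q$ near $2K$ is at negligible distance from both graphs. By \eqref{simple}, $D$ is negligible at the corresponding value of $\zeta$.

As $\psi$ runs through $\mathbb R$, the time at which the lifted angle $\phi$ vanishes runs continuously through any given bounded interval. So these crossings cover a fixed interval of $q$ about $2K$, and $D$ is negligible on the real segment $(-10,10)$. Since $|D|\le1$, the two-constants theorem shows that $D$ is negligible on $\mathcal Q_0$. This contradicts Step 1 and proves \eqref{abs}.

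\medskip
\emph{Step 3: both signs occur.} Let $\mathfrak c\subset\Gamma$ be the loop which $\Omega^-$ maps to the circle at level $\omega$, and let $n=[\omega^2]$. By \eqref{wave} and \eqref{in}, the iterates of $\mathfrak c$ and $\Omega^\pm\mathfrak c$ of order at most $n$ in either direction stay in $r=\omega+O(1)$. There $\Phi$ is the true period map, so it preserves the action $\oint\sum I_j\,d\theta_j$.

The loops $\Phi^{\pm n}\mathfrak c$ and $\Phi^{\pm n}\Omega^\pm\mathfrak c$ have length $O(e^{\lambda n/2})$ and are $O(e^{-\lambda n})$ apart. Hence the actions of $\Omega^-\mathfrak c$ and $\Omega^+\mathfrak c$ differ by a negligible amount.

By \eqref{sc}, $\Omega^+\mathfrak c$ is the graph of a $1$-Lipschitz function with the same range as $\omega+\Delta(\cdot,\omega)$. On $\Lambda$ the symplectic form $\sum r_j^2\,dr_j\wedge d\theta_j$ has density $\asymp\omega^2$. By Stokes' theorem, the areas which this graph encloses above and below level $\omega$ agree up to a negligible amount. By \eqref{abs}, one of them is at least $c\omega^2e^{-2C\omega}$. So both are, and Theorem \ref{TS} follows. \qed

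\section{Application to coupled Duffing oscillators}

It remains to follow the scattering map by true orbits, with control of time. We use the familiar description of the dynamics near a homoclinic cylinder by itineraries; compare \cite{Moe,GT}.

Let $w_n$, $n\in\mathbb Z$, be the transverse homoclinic orbit of $\Psi$, indexed so that $\Gamma$ lies near $w=w_0$. Given integers $0=n_0<n_1<\cdots$ with large gaps, put $\bar w_n=w_{n-n_k}$, where $n_k$ is nearest to $n$. An orbit of $\Phi$ \emph{follows the itinerary} at time $n$ if its $w$-component is within $\varkappa$ of $\bar w_n$. Here $\varkappa$ is a small constant depending only on $\Psi$, and we suppose that $r_0$ was chosen large in terms of it.

\begin{lem}\label{LS}
For each $(\phi,r)$ there is a unique orbit of $\Phi$ which has these coordinates at $n=0$ and follows the itinerary for all $n$. It depends continuously on $(\phi,r)$. If two orbits follow the itinerary for $|n-n'|\le N$ and have the same $(\phi,r)$ at time $n'$, then their distance at time $n$ is at most $Ce^{-\lambda(N-|n-n'|)}$.
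\end{lem}

\begin{proof}
The closure of $\{w_n\}$ is a hyperbolic set. Split the difference $d_n$ of the two orbits into its $(\phi,r)$-part and its stable and unstable parts. In adapted norms, with $\epsilon$ as small as we wish,
\[
|d^c_{n\pm1}|\le e^{\lambda/4}|d^c_n|+\epsilon|d_n|,\quad
|d^s_{n+1}|\le e^{-2\lambda}|d^s_n|+\epsilon|d_n|,\quad
|d^u_{n-1}|\le e^{-2\lambda}|d^u_n|+\epsilon|d_n| .
\]
Iterate these from $n'$, $n'-N$ and $n'+N$, respectively. Then $\|d\|=\max|d_n|e^{\lambda(N-|n-n'|)}$ satisfies $\|d\|\le C+C\epsilon\|d\|$. This proves the estimate and uniqueness.

For existence, take a sequence of $w$-components within $\varkappa$ of $\bar w_n$ on $[-N,N]$. It determines the $(\phi,r)$-components, outwards from $n=0$. Recompute the $w$-components with the Green operator of the linearization of $\Psi$ along $\bar w$. The result is within $C(\varkappa^2+o(1))<\varkappa$ of $\bar w$, where $o(1)$ is small for large $r_0$ and large gaps. Brouwer's theorem gives an orbit segment, and we let $N\to\infty$. Continuity follows from compactness and uniqueness.
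\end{proof}

\begin{proof}[Proof of Theorem \ref{T1}]
Let $C_0\ge4C_1$ be large. Define the itinerary by
\[
A_k=A(Tn_k),\qquad \eta_k=e^{-C_1A_k},\qquad N_k=n_{k+1}-n_k=\lceil\eta_k^{-2}\rceil .
\]
The bound on $\dot A$ gives $|A(t)-A_k|\le C\eta_k^2$ for $Tn_k\le t\le Tn_{k+1}$.

For an orbit following the itinerary, take the point of $\Gamma$ with the same $(\phi,r)$ as the orbit at time $n_k$. Let $(\psi_k,\omega_k)$ be its image under $\Omega^-$, and put $\omega_k^+=\omega_k+\Delta(\psi_k,\omega_k)$.

Suppose that $|\omega_k-A_k|\le1$, and let $N=2[A_k^2]$. Use Lemma \ref{LS} to compare our orbit with orbits through $\Gamma$ and on $\Lambda$. With \eqref{wave}, this shows that the orbit is at negligible distance
\begin{itemize}
\item from $\Phi^{N/2}\mathcal S(\psi_k,\omega_k)$ at time $n_k+N/2$;
\item from $\Phi^{-N/2}(\psi_{k+1},\omega_{k+1})$ at time $n_{k+1}-N/2$;
\item from $\Lambda$ at all times in between.
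\end{itemize}
Under \eqref{in}, the accumulated error is at most $CN_k^2\le e^{CA_k}$ times the error of one step. So it is still negligible, and
\begin{equation}\label{step}
\omega_{k+1}=\omega_k^++\text{negligible},\qquad
\psi_{k+1}=\psi_k-2K+\Delta_1(\psi_k,\omega_k)+TN_k\omega_k^++\text{negligible}.
\end{equation}

Consider the continuous family of orbits with $(\psi_0,\omega_0)=(s,A_0)$, $s\in\mathcal J_0=[0,4K]$. We construct nested closed intervals $\mathcal J_k$ with two properties: $|\omega_k-A_k|\le\eta_k/4$ on $\mathcal J_k$, and a continuous lift of $\psi_k$ maps $\mathcal J_k$ onto an interval of length $4K$.

Suppose that $\mathcal J_k$ has been constructed. On it, $\omega_k^+-A_k$ differs from $\Delta(\psi_k,A_k)$ by at most $\eta_k/2$. By Theorem \ref{TS}, it takes a value $\ge\eta_k/2$ and a value $\le-\eta_k/2$. So it maps some subinterval onto $[-\eta_k/8,\eta_k/8]$.

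On this subinterval \eqref{step} gives $|\omega_{k+1}-A_{k+1}|\le\eta_{k+1}/4$. It also shows that the lift of $\psi_{k+1}$ varies by at least $TN_k\eta_k/4-C>4K$. A further subinterval therefore serves as $\mathcal J_{k+1}$.

Take $s\in\bigcap\mathcal J_k$. Along its orbit $v$ is bounded, and $r=A_k+O(1)$ for $n_k\le n\le n_{k+1}$, with bounds independent of $A$ and $C_0$. As $A\ge C_0$, the forward orbit stays in $r>r_0+1$, so it comes from a solution of \eqref{sys}. By \eqref{aa}, $r_j$ changes by $O(1)$ during one period. Hence $r_j(t)=A(t)+O(1)$ for all $t\ge0$.

For the last two assertions, take $A(t)=C_0^{-1}\log(t+e^{C_0^2})$, and a function $A$ which returns slowly to $C_0$ between higher and higher maxima.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
In the first network the subspace $x_i=\dot x_i=0$, $i\ge3$, is invariant. On it the equations are \eqref{main} with $p=\mu(2+\cos t)$.

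In the second, let the first $m/2$ oscillators move together, and likewise the last $m/2$. On this invariant subspace the equations are \eqref{main} with $p=\frac m2P$ and $a_1=a_2=a+(\frac m2-1)P$. Since $\mu_0(P)$ does not depend on the other coefficients, Theorem \ref{T1} applies for $m\ge2\mu_0(P)$.
\end{proof}

\end{document}
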